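\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ol}{\overline}
\newcommand{\te}{\tilde{e}}
\newcommand{\tf}{\tilde{f}}

\title[Existence of KR crystals: a short uniform proof]
{Existence of Kirillov--Reshetikhin crystals\\
of type $G_2^{(1)}$ and $D_4^{(3)}$: a short uniform proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Naoi's theorem that the Kirillov--Reshetikhin modules
of type $G_2^{(1)}$ and $D_4^{(3)}$ have crystal pseudobases. The proof rests
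on formal properties of the normalized $R$-matrix, and needs neither a
branching rule nor a list of explicit vectors. It applies without change to
every affine type other than $A_{2n}^{(2)}$.
\end{abstract}

\maketitle

\section{Introduction}

The Kirillov--Reshetikhin (KR) modules $W^{r,\ell}$ are finite-dimensional
simple modules over a quantum affine algebra $U_q'(\fg)$. They are indexed by a
node $r\neq 0$ of the Dynkin diagram of $\fg$ and an integer $\ell>0$. A
conjecture of Hatayama et al.\ \cite{HKOTY,HKOTT} predicts that they have
crystal bases. In most known cases what has been constructed is a crystal
pseudobase, in which the basis vectors are specified only up to sign.

Kashiwara \cite{Kas} settled the case $\ell=1$. For general $\ell$, pseudobases
were obtained by Okado and Schilling \cite{OS} in nonexceptional types, by Naoi
\cite{Nao} in types $G_2^{(1)}$ and $D_4^{(3)}$, by Biswal and Scrimshaw
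\cite{BS} for the multiplicity-free nodes, and by Naoi and Scrimshaw \cite{NS}
for the near adjoint nodes. These four papers apply a criterion of Kang et al.\
\cite{KMN2}. One starts from the branching rule of $W^{r,\ell}$ to the
subalgebra of finite type, finds a suitable vector for each summand, and
estimates the values of an invariant bilinear form, the prepolarization, on
these vectors and their images under the $e_i$. In \cite{Nao} this takes a
simultaneous induction on six statements for each of the two types.

The purpose of this paper is to prove the theorem of \cite{Nao} without such
computations. The type of $\fg$ plays no role in the argument, and we obtain
the following.

\begin{Thm*}
Let $\fg$ be of type $G_2^{(1)}$ or $D_4^{(3)}$ or, more generally, of any
affine type other than $A_{2n}^{(2)}$. Then every KR module $W^{r,\ell}$ has a
crystal pseudobase.
\end{Thm*}

The excluded type is covered by \cite{OS}. The theorem includes the nodes of
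$E_7^{(1)}$, $E_8^{(1)}$, $F_4^{(1)}$ and $E_6^{(2)}$ left open in \cite{NS},
for which we know of no earlier proof; the lack of a uniform proof is noted in
\cite{JS}. As in the four papers above, we do not remove the signs.

The proof has two steps, and both use the normalized $R$-matrix $R(z)$ of
$W^{r,\ell}$ with itself. First we show that the prepolarization is positive
definite. If this holds for $W^{r,\ell}$, then the form $(\,\cdot\,,R(z)\,\cdot\,)$
is positive definite at $z=1$, and it stays so until it first degenerates. In
the limit it gives the form on $W^{r,\ell+1}\otimes W^{r,\ell-1}$, and we can
proceed by induction. This is an adaptation of Tadi\'c's method of proving the
unitarity of Speh representations at the ends of complementary series
\cite{T} (see also \cite{Ba}). Secondly we show that the crystal lattice modulo
$q$ is generated by the highest weight vector under the Kashiwara operators.
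Here we compare the degrees in $z$ of some diagonal matrix coefficients of
$R(z)$. This step borrows from the energy function of \cite{KMN1} and the use
of extremal vectors in \cite{AK}. The pseudobase is then found, as in
\cite{KMN2}, among the vectors of norm one in an integral lattice.

We quote the basic facts on the fusion construction that the earlier proofs
also use (Proposition \ref{Prop:KR}), and the standard theory of
$q$-characters, including one property of KR modules (Proposition
\ref{Prop:right}). That property is the first step in Hernandez's proof of the
character formulas from which the branching rules are derived.

Section \ref{Sec:pre} contains this background. In Subsections
\ref{Sub:statement} and \ref{Sub:reduction} we state the theorem precisely and
reduce it to two propositions. We discuss $R(z)$ in Subsection \ref{Sub:R}, and
prove the two propositions in Subsections \ref{Sub:positive} and
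\ref{Sub:stable}.

\section{Preliminaries}\label{Sec:pre}

\subsection{Quantum affine algebra}

Let $\fg$ be an affine Kac--Moody algebra not of type $A_{2n}^{(2)}$, with
simple roots $\alpha_i$ and simple coroots $h_i$ ($i\in I$). The node $0$ is
chosen as in \cite{Kac}, and $\fg_0$ is the simple Lie algebra attached to
$I_0=I\setminus\{0\}$. We normalize the invariant form by
$\min_i(\alpha_i,\alpha_i)=2$. The level zero weights modulo the null root form
the weight lattice $P_0=\bigoplus_{i\in I_0}\Z\varpi_i$ of $\fg_0$, on which
the form is positive definite. For every $i\in I$, including $i=0$, the image
of $\alpha_i$ in $P_0$ is a root of $\fg_0$ with coroot $h_i$. We write $s_i$
for the corresponding reflection in the finite Weyl group $\sW$ of $\fg_0$.

Let $U=U_q'(\fg)$ be the quantum affine algebra over $\Q(q)$ without degree
operator, with the usual generators $e_i,f_i,q^h$. Put
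$q_i=q^{(\alpha_i,\alpha_i)/2}$ and $t_i=q^{(\alpha_i,\alpha_i)h_i/2}$, and let
$e_i^{(n)},f_i^{(n)}$ be the divided powers. We use the coproduct
\[
\Delta(q^h)=q^h\otimes q^h,\qquad
\Delta(e_i)=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad
\Delta(f_i)=f_i\otimes 1+t_i\otimes f_i .
\]
All modules will be finite-dimensional, with a weight decomposition
$M=\bigoplus_{\nu\in P_0}M_\nu$. For a nonzero scalar $a$, possibly in an
extension of $\Q(q)$, the twist $M_a$ is obtained from $M$ by letting $e_0$ and
$f_0$ act as $ae_0$ and $a^{-1}f_0$.

Let $v\in M$ and $v'\in M'$ be weight vectors killed by $e_i$, and put
$m=\langle h_i,\wt v\rangle$ and $n=\langle h_i,\wt v'\rangle$. In the formula
$\Delta(f_i^{(p)})=\sum_j q_i^{j(p-j)}t_i^{p-j}f_i^{(j)}\otimes f_i^{(p-j)}$
with $p=m+n$, only the term $j=m$ acts nontrivially on $v\otimes v'$. Hence
\begin{equation}\label{eq:tensor}
f_i^{(m+n)}(v\otimes v')=f_i^{(m)}v\otimes f_i^{(n)}v'.
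\end{equation}

\subsection{Crystal pseudobases}

For $i\in I$, a vector $v\in M_\nu$ has a unique string decomposition
\begin{equation}\label{eq:string}
v=\sum_{n\geq\max(0,-\langle h_i,\nu\rangle)}f_i^{(n)}y_n,
\qquad y_n\in M_{\nu+n\alpha_i},\quad e_iy_n=0.
\end{equation}
The Kashiwara operators are given by $\tf_iv=\sum_n f_i^{(n+1)}y_n$ and
$\te_iv=\sum_{n\ge1}f_i^{(n-1)}y_n$. If $m=\langle h_i,\nu\rangle\geq0$, then
$\tf_i^{\,m}$ and $\te_i^{\,m}$ are mutually inverse bijections between $M_\nu$
and $M_{s_i\nu}$.

Let $A\subseteq\Q(q)$ be the local ring at $q=0$. A \emph{crystal lattice} is
the $A$-span $L$ of a basis of weight vectors of $M$, such that $L$ is stable
under all $\te_i$ and $\tf_i$. Put $\ol L=L/qL$. A \emph{crystal pseudobase} is
a pair $(L,B)$ of a crystal lattice and a set $B\subseteq\ol L$ of weight
vectors such that
\begin{enumerate}
\item[(a)] $B=B'\sqcup(-B')$ for some $\Q$-basis $B'$ of $\ol L$;
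\item[(b)] all $\te_i$ and $\tf_i$ map $B$ into $B\cup\{0\}$;
\item[(c)] for $b,b'\in B$, the equalities $\tf_ib=b'$ and $\te_ib'=b$ are
equivalent.
\end{enumerate}

\subsection{Polarization}

Let $\psi$ be the anti-involution of $U$ with $\psi(q^h)=q^h$,
$\psi(e_i)=q_i^{-1}t_i^{-1}f_i$ and $\psi(f_i)=q_i^{-1}t_ie_i$. A bilinear
pairing between $M$ and $M'$ is \emph{admissible} if
$(\xi v,v')=(v,\psi(\xi)v')$ for all $\xi\in U$. Such a pairing is also
admissible between $M_a$ and $M'_{a^{-1}}$. Since $\psi$ commutes with
$\Delta$, a tensor product of admissible pairings is admissible. If $v\in M_\nu$
and $v'\in M'_\nu$ are killed by $e_i$, and $0\le n\le m=\langle h_i,\nu\rangle$,
then
\begin{equation}\label{eq:norm}
(f_i^{(n)}v,f_i^{(n)}v')=q_i^{n(m-n)}\begin{bmatrix}m\\ n\end{bmatrix}_{q_i}(v,v').
\end{equation}
The factor on the right lies in $1+qA$, and it equals $1$ when $n=m$.

We order the field $\Q(q)$ by calling an element positive if its values at all
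sufficiently small real $q>0$ are positive. Note that $0\le f\le g$ implies
$f\in gA$. A \emph{prepolarization} is a symmetric admissible form on a module,
and a \emph{polarization} is a positive definite prepolarization. We write
$\|v\|^2=(v,v)$. The next lemma goes back to \cite{KMN2}.

\begin{Lem}\label{Lem:lattice}
If $M$ has a polarization, then $L=\{v\in M\mid \|v\|^2\in A\}$ is a crystal
lattice and $(L,L)\subseteq A$. The induced form $(\ ,\ )_0$ on $\ol L$ is
positive semidefinite. With respect to it, $\te_i$ and $\tf_i$ are adjoint to
each other and do not increase norms.
\end{Lem}

\begin{proof}
Take an orthogonal basis of weight vectors, scaled so that each squared norm
lies in $A\setminus q^2A$. A sum of nonnegative elements lies in $A$ only if
each term does, so $L$ is the $A$-span of this basis. Hence $(L,L)\subseteq A$
and $(\ ,\ )_0$ is semidefinite. Terms of \eqref{eq:string} with different $n$
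are orthogonal. So \eqref{eq:norm} shows that $v\in L$ if and only if all $y_n$
lie in $L$. It also shows that $(v,v')\equiv\sum_n(y_n,y_n')$ modulo $qA$ for
$v,v'\in L_\nu$, where the $y'_n$ are the components of $v'$. The remaining
assertions follow, because $\te_i$ and $\tf_i$ shift the index $n$.
\end{proof}

\subsection{Fundamental representations and KR modules}\label{Sub:KR}

Fix $r\in I_0$. Put $k=(\alpha_r,\alpha_r)/2$ if $\fg$ is untwisted, and $k=1$
if $\fg$ is twisted. Let $W^1=W(\varpi_r)$ be the fundamental representation of
\cite{Kas}, and $v_1\in W^1$ a nonzero vector of weight $\varpi_r$. The KR
module $W^\ell=W^{r,\ell}$ is the submodule of
\[
W^1_{q^{k(1-\ell)}}\otimes W^1_{q^{k(3-\ell)}}\otimes\cdots\otimes W^1_{q^{k(\ell-1)}}
\]
generated by $v_\ell=v_1^{\otimes\ell}$. It coincides with the module given by
the fusion construction (see \cite{OS,NS}). We let $W^0$ be the trivial module,
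with a basis vector $v_0$ of norm $1$.

Let $K_\Z\subseteq\Q(q)$ be the ring of fractions $f/g$ with
$f\in\Z[q,q^{-1}]$ and $g\in1+q\Z[q]$, and let $U_{K_\Z}$ be the
$K_\Z$-subalgebra of $U$ generated by all $e_i,f_i,q^h$. The following facts
are taken from \cite[Theorems 5.17 and 9.2]{Kas},
\cite[Proposition 3.4.3]{KMN2} and \cite[Propositions 2.4 and 2.6]{OS}.

\begin{Prop}\label{Prop:KR}\
\begin{enumerate}
\item[(i)] $W^\ell$ is absolutely simple. Its weights lie in the convex hull of
the $\sW$-orbit of $\ell\varpi_r$, and $v_\ell$ spans its weight space of weight
$\ell\varpi_r$.
\item[(ii)] $W^\ell$ has a nondegenerate prepolarization with $\|v_\ell\|^2=1$,
which takes values in $K_\Z$ on $U_{K_\Z}v_\ell$. For $\ell=1$ it is a
polarization.
\item[(iii)] If $n_1\geq\cdots\geq n_p$ are integers, then
$W^1_{q^{n_1}}\otimes\cdots\otimes W^1_{q^{n_p}}$ is generated by
$v_1^{\otimes p}$.
\end{enumerate}
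\end{Prop}

\subsection{Tensor products of KR modules}\label{Sub:tensor}

In this subsection we embed $\Q(q)$ in $\C$ by giving $q$ a transcendental
value, and extend scalars to $\C$. We use $q$-characters, for which we refer to
\cite{FR,FM} in untwisted types and to \cite{H2} in twisted types.

The $q$-character $\chi_q$ is a ring homomorphism from the Grothendieck ring to
a ring of Laurent polynomials in variables $Y_{i,a}$ ($i\in I_0$,
$a\in\C^\times$). It refines the ordinary character and has nonnegative
coefficients on modules. (If $\fg$ is twisted of order $p$, then $Y_{i,a}$
stands for the variable of \cite{H2} with parameter $a^p$ or $a$, according as
$\alpha_i$ is long or short.) A simple module is determined by its highest
monomial, which is \emph{dominant}, that is, has no negative exponent. Twisting
by $a$ replaces $Y_{i,b}$ with $Y_{i,ab}$. We rescale the parameters so that
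$W^1$ has highest monomial $Y_{r,1}$. Then $W^\ell$ has highest monomial
\begin{equation}\label{eq:highest}
m_\ell=Y_{r,q^{k(1-\ell)}}Y_{r,q^{k(3-\ell)}}\cdots Y_{r,q^{k(\ell-1)}}.
\end{equation}

Let $\Gamma$ be the group of numbers $\zeta q^n$ with $\zeta$ a root of unity
and $n\in\Z$. We call $n$ the \emph{position} of the variable $Y_{i,\zeta q^n}$.

\begin{Prop}[\cite{H1,H2}]\label{Prop:right}
All variables occurring in $\chi_q(W^\ell)$ have parameters in $\Gamma$. Let
$m\neq m_\ell$ be a monomial of $\chi_q(W^\ell)$, and $n$ the largest position
of a variable occurring in $m$. Then $n\geq k(\ell+1)$, and the variables of
position $n$ that occur in $m$ have negative exponents.
\end{Prop}

In the usual notation, $m\le m_\ell A_{r,q^{k\ell}}^{-1}$, and therefore $m$ is
right-negative. See \cite[Section 4]{H1} for untwisted types and
\cite[Section 6]{H2} for twisted types. The twisted case also follows from the
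simply-laced one, since by \cite{H2} the $q$-character of a twisted KR module
is obtained from a simply-laced one by a substitution of variables that
preserves positions.

We derive two consequences by standard arguments (cf.\ \cite{Nak,H1}).

\begin{Lem}\label{Lem:tensor}
Let $\ell,\ell'\geq1$.
\begin{enumerate}
\item[(i)] $W^\ell_a\otimes W^{\ell'}$ is simple if $a\notin\Gamma$, or if
$a=q^n$ with $n\in\Z$ and $|n+k(\ell-\ell')|<2k$.
\item[(ii)] $W^{\ell+1}\otimes W^{\ell-1}$ is generated by
$v_{\ell+1}\otimes v_{\ell-1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Every composition factor contributes a dominant monomial. So it is enough
to show that a product of monomials of the two factors is dominant only if both
are highest. If $a\notin\Gamma$, this holds because the two factors involve
different variables. In the other case, the largest positions in the two
highest monomials differ by less than $2k$. By Proposition \ref{Prop:right}, a
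monomial that is not highest reaches beyond both of them, and has negative
exponents at its largest position. Thus if either of the two monomials is not
highest, their product has a negative exponent at its largest position.

(ii) We may assume $\ell\geq2$. Call a module \emph{cyclic} if it has a
one-dimensional highest weight space which generates it. A cyclic module maps
onto the simple module with the same highest monomial. Let $S$ be a simple
module with highest monomial $\prod_jY_{r,q^{n_j}}$, where all $n_j\le k\ell$.
Then $S$ is a quotient of a product as in Proposition \ref{Prop:KR}\,(iii).
Hence so is $W^1_{q^{k\ell}}\otimes S$, which is therefore cyclic. Taking
$S=W^\ell_{q^{-k}}$, we obtain a surjection
$W^1_{q^{k\ell}}\otimes W^\ell_{q^{-k}}\to W^{\ell+1}$. By (i) we may also take
$S=W^\ell_{q^{-k}}\otimes W^{\ell-1}$. So $W^{\ell+1}\otimes W^{\ell-1}$ is a
quotient of the cyclic module
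$W^1_{q^{k\ell}}\otimes W^\ell_{q^{-k}}\otimes W^{\ell-1}$.
\end{proof}

Assertion (ii) does not depend on the ground field, so it holds over $\Q(q)$.

\section{Main theorem}

\subsection{Statement of the main theorem}\label{Sub:statement}

We keep the node $r$ and the notation of Subsection \ref{Sub:KR}.

\begin{Thm}\label{Thm:main}
Let $\ell\geq1$ and $L=\{v\in W^{\ell}\mid\|v\|^2\in A\}$. Then $L$ is a
crystal lattice. Let $B$ be the set of nonzero vectors of $\ol L$ obtained from
the classes of $\pm v_\ell$ by applying sequences of Kashiwara operators. Then
$(L,B)$ is a crystal pseudobase of $W^\ell$.
\end{Thm}

The main theorem of \cite{Nao} is the case where $\fg$ is of type $G_2^{(1)}$
or $D_4^{(3)}$ and $r=2$ is the node not adjacent to $0$. In that case $k=1$.

\subsection{Reduction to two propositions}\label{Sub:reduction}

From now on we write $V=W^\ell$, $u=v_\ell$ and $\lambda=\ell\varpi_r$.

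\begin{Prop}\label{Prop:positive}
For every $\ell$, the prepolarization of $W^\ell$ is a polarization.
\end{Prop}

Granting this, Lemma \ref{Lem:lattice} applies to $V$. Let $\ol u\in\ol L$ be
the class of $u$.

\begin{Prop}\label{Prop:stable}
Let $X=\bigoplus_\nu X_\nu$ be a nonzero weight-graded subspace of $\ol L$
which is stable under all Kashiwara operators. Then $\ol u\in X$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
By Lemma \ref{Lem:lattice}, the orthogonal complement $B^\perp\subseteq\ol L$
is weight-graded and stable under the Kashiwara operators. It does not contain
$\ol u$, so it is zero. Hence $(\ ,\ )_0$ is positive definite and $B$ spans
$\ol L$.

The Kashiwara operators preserve $U_{K_\Z}u$. Indeed, the nonzero $q_i$-integers
are units of $K_\Z$. If $y_p$ is the last nonzero component in
\eqref{eq:string} of a weight vector $v\in U_{K_\Z}u$, then $e_i^{(p)}v$ is
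$y_p$ times a nonzero $q_i$-binomial coefficient. So $y_p$ lies in $U_{K_\Z}u$,
and by induction so do all $y_n$.

The elements of $K_\Z\cap A$ take integer values at $q=0$. Therefore
$(b,b')_0\in\Z$ for all $b,b'\in B$, by Proposition \ref{Prop:KR}\,(ii). Since
the Kashiwara operators do not increase norms, we have $0<(b,b)_0\le1$, and so
$(b,b)_0=1$. By the Cauchy--Schwarz inequality, two elements of $B$ are either
orthogonal or equal up to sign. This proves (a), and (b) holds by definition.
Finally, each of the equalities in (c) is equivalent to
$(\tf_ib,b')_0=(b,\te_ib')_0=1$.
\end{proof}

\subsection{The normalized $R$-matrix}\label{Sub:R}

We identify all the modules $V_a\otimes V_b$ with the space $V\otimes V$,
equipped with the product form. This form is an admissible pairing between
$V_a\otimes V_b$ and $V_{a^{-1}}\otimes V_{b^{-1}}$.

Let $z$ be transcendental over $\Q(q)$. By Lemma \ref{Lem:tensor}\,(i), the
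module $V_z\otimes V$ is absolutely simple, and $V\otimes V_z$ has the same
$q$-character. Hence there is a unique isomorphism
\[
R(z)\colon V_z\otimes V\longrightarrow V\otimes V_z
\]
fixing $u\otimes u$. It is the unique solution of a linear system over
$\Q(q)(z)$, so its entries lie in this field. By twisting, $R(a/b)$ is a
homomorphism from $V_a\otimes V_b$ to $V_b\otimes V_a$ whenever it is defined.

\begin{Lem}\label{Lem:R}\
\begin{enumerate}
\item[(i)] $R(z)$ is self-adjoint, and $R(z^{-1})R(z)=\id$.
\item[(ii)] Every pole $\gamma\neq0$ of $R(z)$ has the form
$\gamma=\zeta q^n\in\Gamma$, with $|n|\geq2k$ if $\zeta=1$. Moreover
$R(1)=\id$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) The adjoint of $R(z)$ is a homomorphism
$V\otimes V_{z^{-1}}\to V_{z^{-1}}\otimes V$ fixing $u\otimes u$. After twisting
by $z$, uniqueness shows that it equals $R(z)$. The composite $R(z^{-1})R(z)$
is an endomorphism of a simple module and fixes $u\otimes u$, so it is the
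identity.

(ii) The leading coefficient of $R(z)$ at a pole $\gamma\neq0$ is a nonzero
homomorphism $V_\gamma\otimes V\to V\otimes V_\gamma$ which kills $u\otimes u$.
So $V_\gamma\otimes V$ is not simple, and Lemma \ref{Lem:tensor}\,(i) gives the
first assertion. In particular $R(1)$ is defined. It is an endomorphism of the
simple module $V\otimes V$ fixing $u\otimes u$, so it is the identity.
\end{proof}

We clear denominators by putting
\begin{equation}\label{eq:N}
d(z)=\prod_\gamma\frac{z-\gamma}{1-\gamma},\qquad
N(z)=d(z)R(z)=\sum_{j\in\Z}N_jz^j ,
\end{equation}
where $\gamma$ runs over the nonzero poles, each repeated according to its
order. Then $d(z)$ and the Laurent polynomial $N(z)$ are defined over $\Q(q)$,
and $N(1)=\id$. For $\gamma=\zeta q^n\neq1$, both $1/(1-\gamma)$ and
$\gamma/(1-\gamma)$ are regular at $q=0$. Hence $d(z)\in A[z]$.

\subsection{Proof of Proposition \ref{Prop:positive}}\label{Sub:positive}

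The assertion holds for $\ell=0,1$. We assume that it holds for $V=W^\ell$,
where $\ell\geq1$, and prove it for $W^{\ell+1}$.

Let $M$ be a module with a one-dimensional highest weight space, spanned by $v$.
For $\xi\in U$, let $\phi_M(\xi)$ be the coefficient of $v$ in the weight
decomposition of $\xi v$. The function $\phi_M$ does not change if $M$ is
replaced by the composition factor containing the highest weight. So it depends
only on the highest monomial of $M$. By \eqref{eq:highest}, the modules
$V_{q^k}\otimes V_{q^{-k}}$ and $W^{\ell+1}\otimes W^{\ell-1}$ have the same
highest monomial, and therefore the same function $\phi$.

Let $v\in W^{\ell+1}$. By Lemma \ref{Lem:tensor}\,(ii), there is $\xi\in U$
with $v\otimes v_{\ell-1}=\xi(v_{\ell+1}\otimes v_{\ell-1})$. Consider the
Laurent polynomial
\[
p(x)=\phi_{V_x\otimes V_{x^{-1}}}\big(\psi(\xi)\xi\big)\in\Q(q)[x,x^{-1}].
\]
By admissibility and the preceding paragraph,
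\begin{equation}\label{eq:end}
\|v\|^2=\|v\otimes v_{\ell-1}\|^2
=\phi_{W^{\ell+1}\otimes W^{\ell-1}}\big(\psi(\xi)\xi\big)=p(q^k).
\end{equation}
On the other hand, let $y(x)=\xi(u\otimes u)$, computed in
$V_x\otimes V_{x^{-1}}$. The homomorphism $R(x^2)$ maps this module to
$V_{x^{-1}}\otimes V_x$, with which it is admissibly paired. Hence
\begin{equation}\label{eq:family}
\big(y(x),R(x^2)y(x)\big)
=\big(u\otimes u,\,R(x^2)\psi(\xi)y(x)\big)=p(x).
\end{equation}

Now specialize $q$ to a real number $\tau\in(0,1)$. We take $\tau$ so small
that the finitely many coefficients involved are defined at $\tau$, and that
the product form on $V\otimes V$ is positive definite there. By Lemma
\ref{Lem:R}\,(ii), the polynomial $d(z)$ has no real zero between $\tau^{2k}$
and $\tau^{-2k}$. So for $\tau^k<x\le1$ both $R(x^2)$ and its inverse
$R(x^{-2})$ are defined. Thus $(\,\cdot\,,R(x^2)\,\cdot\,)$ is a continuous
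family of nondegenerate real symmetric forms on this interval. It is positive
definite at $x=1$, and hence throughout the interval. By \eqref{eq:family} we
have $p(x)\geq0$ there, and by continuity $p(\tau^k)\geq0$.

This holds for all small $\tau$, so \eqref{eq:end} gives $\|v\|^2\geq0$ in
$\Q(q)$. The form on $W^{\ell+1}$ is therefore positive semidefinite. It is
also nondegenerate, so it is positive definite. \qed

\subsection{Proof of Proposition \ref{Prop:stable}}\label{Sub:stable}

We now know that the form on $V\otimes V$ is positive definite. For
$0\neq y\in V\otimes V$, put
\[
\rho(y)=\frac{(N(z)y,y)}{\|y\|^2}\in\Q(q)[z,z^{-1}].
\]

\begin{Lem}\label{Lem:rho}
The coefficients of $\rho(y)$ lie in $A$, and its reduction
$\ol\rho(y)\in\Q[z,z^{-1}]$ modulo $q$ is nonzero. If
$\|y'\|^2\in qA\,\|y\|^2$, then $\ol\rho(y+y')=\ol\rho(y)$.
\end{Lem}

\begin{proof}
By Lemma \ref{Lem:R}\,(i), each $N_j$ is self-adjoint and
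$N(z^{-1})N(z)=d(z^{-1})d(z)\,\id$. Comparing constant terms gives
$\sum_jN_j^2=c\,\id$ with $c\in A$. Hence $\|N_jy\|^2\le c\|y\|^2$, and the
Cauchy--Schwarz inequality gives
\[
(N_jy,y')^2\le c\,\|y\|^2\|y'\|^2\qquad\text{for all } y,y'\in V\otimes V.
\]
Taking $y'=y$, we see that the coefficients of $\rho(y)$ lie in $A$. Since
$N(1)=\id$, the value of $\ol\rho(y)$ at $z=1$ is $1$. If
$\|y'\|^2\in qA\|y\|^2$, the same inequalities show that $(N_jy,y')$,
$(N_jy',y')$ and $(y,y')$ all lie in $qA\|y\|^2$. This proves the last
assertion.
\end{proof}

For $w\in\sW$, let $u_w$ span the one-dimensional space $V_{w\lambda}$. For
$0\neq b\in\ol L$, choose a lift $v\in L$ and put
\[
\rho_w(b)=\ol\rho(v\otimes u_w).
\]
We have $\|v\|^2\notin q^2A$, while the vectors of $qL$ have squared norm in
$q^2A$. So by Lemma \ref{Lem:rho}, $\rho_w(b)$ is a nonzero Laurent polynomial
which does not depend on the choices.

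Let $X$ be as in the proposition. If $m=\langle h_i,\nu\rangle\geq0$, then
$\tf_i^{\,m}$ maps $X_\nu$ bijectively onto $X_{s_i\nu}$. So the set of weights
of $X$ is $\sW$-invariant, and among its elements of maximal length we can
choose a dominant one, say $\mu$. It suffices to show that $\mu=\lambda$,
because $\ol L_\lambda=\Q\ol u$. For $w\in\sW$ define
\[
D(w)=\max\{\deg\rho_w(b)\mid 0\neq b\in X_{w\mu}\},
\]
where $\deg$ denotes the largest exponent of $z$. The maximum exists since
$N(z)$ has finitely many terms. We claim that
\begin{equation}\label{eq:D}
D(s_iw)=D(w)+\delta_{i0}\langle h_i,w(\mu-\lambda)\rangle
\qquad(i\in I,\ w\in\sW).
\end{equation}

Put $m=\langle h_i,w\mu\rangle$ and $n=\langle h_i,w\lambda\rangle$. Since $\mu$
and $\lambda$ are both dominant, $mn\geq0$. Replacing $w$ by $s_iw$ changes the
signs of $m$ and $n$ and turns \eqref{eq:D} into an equivalent equation. So we
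may assume $m,n\geq0$. Then $w\mu+\alpha_i$ is longer than $\mu$, and
$w\lambda+\alpha_i$ is longer than $\lambda$. Therefore $\te_iX_{w\mu}=0$ and
$e_iu_w=0$.

Let $0\neq b\in X_{w\mu}$, with a lift $v\in L_{w\mu}$. Replacing $v$ by
$v-\tf_i\te_iv$, which is again a lift of $b$, we may assume $e_iv=0$. Put
\[
y=v\otimes u_w,\qquad y'=f_i^{(m)}v\otimes f_i^{(n)}u_w ,
\]
where the $f_i$ act in the untwisted module $V$. Then $\ol\rho(y)=\rho_w(b)$
and $\ol\rho(y')=\rho_{s_iw}(\tf_i^{\,m}b)$. Also $\|y'\|^2=\|y\|^2$ by
\eqref{eq:norm}. By \eqref{eq:tensor},
\[
f_i^{(m+n)}y=z^{-\delta_{i0}m}y'\ \text{ in } V_z\otimes V,\qquad
f_i^{(m+n)}y=z^{\delta_{i0}n}y'\ \text{ in } V\otimes V_{z^{-1}}.
\]
The vectors $N(z)y\in V\otimes V_z$ and $y\in V\otimes V_{z^{-1}}$ are killed
by $e_i$. Applying \eqref{eq:norm} to them, and using that $N(z)$ is a
homomorphism, we obtain
\[
(N(z)y,y)=\big(N(z)f_i^{(m+n)}y,\ f_i^{(m+n)}y\big)
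=z^{\delta_{i0}(n-m)}(N(z)y',y').
\]
Thus $\rho_{s_iw}(\tf_i^{\,m}b)=z^{\delta_{i0}(m-n)}\rho_w(b)$. Since
$\tf_i^{\,m}\colon X_{w\mu}\to X_{s_iw\mu}$ is bijective, \eqref{eq:D} follows.

The reflections $s_i$ with $i\in I_0$ generate $\sW$, so \eqref{eq:D} shows
that $D$ is constant. The case $i=0$ of \eqref{eq:D} now gives
$\langle h_0,w(\mu-\lambda)\rangle=0$ for every $w\in\sW$. The group $\sW$ acts
irreducibly on $\Q\otimes P_0$, and $h_0$ is a nonzero linear form on this
space. Hence $\mu=\lambda$. This proves Proposition \ref{Prop:stable}, and with
it Theorem \ref{Thm:main}. \qed

\end{document}
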